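\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,esint,enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\rev}{\boldsymbol{r}}
\newcommand{\lev}{\boldsymbol{\ell}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\uin}{u_{\rm in}}
\newcommand{\oin}{\omega_{\rm in}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Continuous solutions of 1D conservation laws]{The boundary between uniqueness and non-uniqueness for continuous solutions to 1D hyperbolic systems}
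\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{35L65, 35A02, 35B65, 76N10}
\keywords{Conservation laws, continuous solutions, convex integration, gas dynamics, entropy}

\begin{document}
\begin{abstract}
We give a condition on the second derivatives of the flux of an $n\times n$ system of conservation laws, involving no smallness, under which every continuous initial value has infinitely many continuous solutions. It holds for isentropic gas dynamics, and for the full Euler system with $1<\gamma<5/3$. For genuinely nonlinear $2\times2$ systems the result is sharp in three respects. Apart from degenerate cases, continuous solutions are unique when the condition fails. The threshold for uniqueness among the moduli of continuity $\exp(-|\log r|^\vartheta)$ is $\vartheta=1/2$, so H\"older solutions of any exponent are unique. Finally, one convex entropy inequality restores uniqueness. An explicit example shows that this last fact is false without genuine nonlinearity.
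\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The purpose of this paper is to decide when a continuous weak solution of
\begin{equation}\label{cons}
\p_tu+\p_xf(u)=0,\qquad t>0,\quad x\in\T=\R/\Z,
\end{equation}
is determined by its initial value. The flux $f$ is smooth on a convex open set $\V\subset\R^n$, and $Df$ has real eigenvalues $\Lambda_1<\dots<\Lambda_n$. We fix smooth right and left eigenvectors with $\lev_i\cdot\rev_j=\delta_{ij}$.

A continuous solution passes every admissibility test that is applied to shocks. Among small BV solutions such a test gives uniqueness, by Bressan and De Lellis \cite{BDL}. Chen, Vasseur and Yu \cite{CVY} discovered that this is false in general. For $2\times2$ systems whose genuine nonlinearity is small compared with the curvature of the rarefaction curves, they constructed two continuous solutions with a common initial value. Their hypothesis fails at every state of the $p$-system, as noted in \cite{LP}. In the other direction, Cheng, Faile and Krupa \cite{CFK} proved that small $C^\alpha$ solutions of genuinely nonlinear $2\times2$ systems are unique if $\alpha>1/2$. These works leave three questions: which systems have non-unique continuous solutions, how regular such solutions can be, and whether an entropy inequality excludes them. See \cite[Section 1]{CVY} and \cite[Open Problem 2]{CFK} for the last two.

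Our answers are expressed through
\[
\bb_j:=\tfrac12D^2f(\rev_j,\rev_j),\qquad \Gamma_{ij}:=\lev_i\cdot\bb_j .
\]
The diagonal entries are $\Gamma_{ii}=\frac12\rev_i\cdot\nabla\Lambda_i$. The other entries measure the bending of the rarefaction curves.

\begin{definition}\label{defC}
System \eqref{cons} satisfies the condition $\mathcal C$ on $\V$ if the following hold.
\begin{enumerate}[label=\rm(C\arabic*)]
\item There is a smooth $c:\V\to(0,\infty)^n$ such that
\[
\Big(\sum_{j}\Gamma_{ij}c_j\Big)\Big(\sum_{j\ne i}\Gamma_{ij}c_j\Big)>0\qquad\text{for every }i.
\]
\item Either $\Gamma$ is invertible on $\V$, or $\Gamma$ has rank $n-1$ on $\V$ and $\nu\cdot f$ is affine for some $\nu\ne0$.
\end{enumerate}
\end{definition}

\subsection{Main results}
By a \emph{continuous solution} on $[0,T]$ we mean a map $u\in C^0([0,T]\times\T;\V)$ that solves \eqref{cons} in distributions. For $T=\infty$ the interval is $[0,\infty)$.

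\begin{theorem}\label{thmA}
Assume $\mathcal C$, and let $K\subset\V$ be compact. There is $\eta>0$ with the following property. Let $\uin\in C^0(\T;K)$ have modulus of continuity $\oin$, and let $0<T\le\infty$ satisfy $\oin(T)\le\eta$. Then there are infinitely many continuous solutions on $[0,T]$ with initial value $\uin$.

If $\uin$ is H\"older continuous, each of them can be taken with a space-time modulus of continuity of the form
\begin{equation}\label{mod1}
C\exp\big(-c\sqrt{|\log r|}\,\big),\qquad c>0.
\end{equation}
\end{theorem}

So non-uniqueness holds for every continuous initial value, locally in time, and globally if the oscillation is small. Constant initial values are included.

For the converse we take $n=2$ and assume that both fields are genuinely nonlinear. We then orient the eigenvectors so that $\Gamma_{11},\Gamma_{22}>0$.

\begin{theorem}\label{thmB}
Let $u$ be a continuous solution of a genuinely nonlinear $2\times2$ system on $[0,T]$, $T<\infty$. Assume one of the following.
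\begin{enumerate}[label=\rm(\alph*)]
\item Locally uniformly in $t\in(0,T)$, the modulus of continuity of $u(t,\cdot)$ is $O(\Omega(r))$ as $r\to0$, where
\begin{equation}\label{mod2}
\Omega(r):=\exp\big(-\sqrt{|\log r|\,\log|\log r|}\,\big).
\end{equation}
\item $\p_tE(u)+\p_xG(u)\le0$ for one smooth entropy pair $(E,G)$ with $D^2E>0$.
\item $\Gamma_{12}<0$, $\Gamma_{21}<0$ and $\det\Gamma>0$ on the range of $u$.
\end{enumerate}
Then $u$ is locally Lipschitz in $(0,T)\times\T$, and for some $C$
\begin{equation}\label{oleinik}
-\frac C{T-t}\le\lev_i(u)\cdot\p_xu\le\frac Ct\qquad\text{a.e.},\quad i=1,2.
\end{equation}
Two such solutions with the same initial value are equal.
\end{theorem}

\begin{corollary}\label{cor}
Consider a genuinely nonlinear $2\times2$ system with $\Gamma_{12}\Gamma_{21}\det\Gamma\ne0$ on $\V$. If $\mathcal C$ holds, every continuous initial value has infinitely many continuous solutions for a short time. If $\mathcal C$ fails, no initial value has more than one.
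\end{corollary}

\begin{remark}
Hypothesis (a) covers H\"older solutions of every positive exponent and of any size. In particular there is no Onsager-type H\"older threshold. For a genuinely nonlinear $2\times2$ system satisfying $\mathcal C$, uniqueness among solutions with modulus $C\exp(-c|\log r|^\vartheta)$, for some $c,C>0$, holds if and only if $\vartheta>1/2$.
\end{remark}

\begin{remark}
We do not close the gap between \eqref{mod1} and \eqref{mod2}, which is a factor of order $\sqrt{\log|\log r|}$ in the exponent. Nor do we classify all the degenerate systems left out of Corollary \ref{cor}.
\end{remark}

Theorem \ref{thmB}(b) contrasts with what is known for bounded solutions. Krupa \cite{Kr} found a $p$-system with infinitely many bounded solutions satisfying the energy inequality, and Lorent and Peng \cite{LP} obtained such solutions in the genuinely nonlinear case. It also contrasts with the multidimensional case, where Giri and Kwon \cite{GK} constructed non-unique continuous entropy solutions. The closest rigidity results known to us, besides \cite{CFK}, are those of Dafermos \cite{Da06} for continuous solutions of scalar laws, and the Liouville theorem of Ancona, Marconi and Talamini \cite{AMT} for solutions that conserve all entropies.

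Theorem \ref{thmA} is proved by convex integration, in the tradition of \cite{Gr,DS}. From \cite{CVY} we take the use of characteristic waves, of the vectors $\bb_j$, and of a second order corrector. The proof of Theorem \ref{thmB} uses the entropies behind the kinetic formulation of Perthame and Tzavaras \cite{PT}, a Lagrangian change of variables as in \cite{Wa}, commutator estimates as in \cite{CET}, relative entropies \cite{Da}, and sup-convolutions \cite{LL}.

\subsection{Comment on Condition $\mathcal C$}
The condition does not depend on the normalization of the eigenvectors, and it is invariant under linear changes of unknowns. For $n=2$, (C1) forces $\Gamma_{12}\Gamma_{21}\neq0$, and we set
\[
\alpha_1:=\Gamma_{11}/\Gamma_{12},\qquad\alpha_2:=\Gamma_{22}/\Gamma_{21}.
\]
By Lemma \ref{lemC} below, (C1) then excludes only the region
\begin{equation}\label{excluded}
\alpha_1<0,\qquad\alpha_2<0,\qquad\alpha_1\alpha_2\ge1.
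\end{equation}
With unit eigenvectors, the condition $\mathcal C_\ep$ of \cite{CVY} says that $\Gamma_{12}\Gamma_{21}\ne0$ and $|\alpha_1|,|\alpha_2|\le\ep$ at the origin; see the proof of \cite[Lemma 2.1]{CVY}. For every $\ep<1$ it implies $\mathcal C$ near the origin. Thus \cite[Theorem 1.1]{CVY} follows from Theorem \ref{thmA}, with $\V$ a small ball and $\uin$ constant.

\subsection{Examples}
The first examples are the equations of gas dynamics.

\begin{theorem}\label{thmgas}
Condition $\mathcal C$ holds on the whole state space, away from vacuum, for
\begin{enumerate}[label=\rm(\roman*)]
\item the $p$-system with $p'<0$ and $p''\neq0$;
\item the isentropic Euler system with $p'>0$ and $(\rho p)''\ne0$;
\item the full Euler system of an ideal gas with positive pressure and $1<\gamma<5/3$.
\end{enumerate}
\end{theorem}

The second example shows that genuine nonlinearity is needed in Theorem \ref{thmB}(b). Define $f$ near $0\in\R^2$ through the coordinates $(w,z)$ by
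\begin{equation}\label{example}
u=(w+z^2,\;w^2+z),\qquad f(u)=(-w+z^2,\;-w^2+z).
\end{equation}
This system has speeds $\pm1$ and satisfies $\mathcal C_\ep$ for every $\ep$. It has the entropy pair
\[
E=w^2+w^3+z^2+z^3,\qquad G=-w^2-w^3+z^2+z^3,
\]
and $D^2_uE>0$ near $0$.

\begin{theorem}\label{thment}
In every ball centered at $0$, System \eqref{example} has infinitely many global continuous solutions that share one initial value and satisfy $\p_tE(u)+\p_xG(u)=0$.
\end{theorem}

Section \ref{secideas} explains the mechanisms. Sections \ref{seccell} and \ref{secind} prove Theorem \ref{thmA}, and Sections \ref{sectube} and \ref{secreg} prove Theorem \ref{thmB}. The examples are treated in Section \ref{secex}. Estimates on mollification are collected in Appendix \ref{app}.

\section{Ideas of the proof}\label{secideas}
Apart from Lemma \ref{lemC} and the proof of Corollary \ref{cor}, this section is informal.

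Suppose that $\p_tu+\p_x[f(u)+R]=0$, with an error $R$ of size $a^2$. Add to $u$ one wave $a\sqrt{c_j}\,g_j\rev_j$ of each family, where $g_j$ travels with speed $\Lambda_j$ and has mean $0$ and mean square $1$. The quadratic part of the flux changes on average by $a^2e$, with $e=\sum c_j\bb_j$. The difficulty is its oscillating part, which is just as large.

A corrector of order $a^2$ can change the $i$-th component of the flux at will, except for its averages along $i$-characteristics. These averages equal $a^2(\lev_i\cdot e)h_i$, where
\[
h_i=\frac{\Gamma_{ii}c_ig_i^2+\sum_{j\ne i}\Gamma_{ij}c_j}{\sum_j\Gamma_{ij}c_j}.
\]
Each $h_j$ has mean $1$, so $a^2h_1\cdots h_n\,e$ has exactly these averages. We therefore do not try to make the oscillation small. We turn it into a multiple of $e$. If the waves are almost square, then $g_i^2$ takes values essentially in $[0,1]$, and (C1) says that every $h_i$ is positive. So the error decreases at every point.

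Each step reduces $a$ by a fixed factor and multiplies the frequency by a power of $1/a$. After $k$ steps the frequency is $e^{O(k^2)}$, which gives \eqref{mod1}.

Uniqueness comes from the points where $g_i=0$, which a continuous wave cannot avoid. A primitive of the wave has an extremum there. A maximum principle shows that a wave of amplitude $a$ and length $r$ must be sustained by oscillations of comparable amplitude and of length $O(ar)$. Hypothesis (a) leaves no room for this cascade. Under (c), the energies of the two families would have to satisfy two incompatible inequalities. Under (b), adding a multiple of the entropy to the conserved quantities changes $\Gamma_{12}$ and $\Gamma_{21}$, and we can arrange the signs in (c).

\begin{lemma}\label{lemC}
For $n=2$, {\rm(C1)} holds if and only if, at every state, $\Gamma_{12}\Gamma_{21}\ne0$ and \eqref{excluded} fails.
\end{lemma}
\begin{proof}
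With $s=c_2/c_1>0$, the inequalities in (C1) are $\alpha_1+s>0$ and $1+\alpha_2s>0$. They define an open interval, which is empty exactly under \eqref{excluded}. A smooth choice of $s$ is obtained with a partition of unity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The entries and the determinant of $\Gamma$ have constant signs on $\V$. By Lemma \ref{lemC}, $\mathcal C$ fails exactly when the inequalities in (c) hold on $\V$. Apply Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

Throughout, $y=(t,x)$. We fix an even smooth probability density $\varphi$ supported in $\{\frac12\le|x|\le1\}$, and set $\varphi_r=r^{-1}\varphi(\cdot/r)$.

\section{Subsolutions and approximation scheme}\label{seccell}

\subsection{Subsolutions}
Assume $\mathcal C$. The span $W$ of the $\bb_j(u)$ does not depend on $u$: it is $\R^n$ or $\nu^\perp$. We call the second case \emph{constrained}. Put $e=\sum c_j\bb_j$. By (C1), $\lev_i\cdot e\ne0$ for all $i$.

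In the constrained case $\nu\cdot e=0$, so $\nu$ is not a left eigenvector. Hence $\nu\cdot u$ and the linear part of $\nu\cdot f$ are independent. After a linear change of unknowns, and after subtracting a constant from $f$, we may assume that
\[
f^{(1)}(u)=u^{(2)},\qquad W=\{z:z^{(1)}=0\}.
\]
In both cases we rescale $c$ so that $|e|=1$.

Let $\phi:[0,T]\times\R\to\R^n$ be $C^1$, with $\nabla\phi$ periodic in $x$, and set
\[
u=\p_x\phi,\qquad R=-\p_t\phi-f(u).
\]
We call $\phi$ a \emph{subsolution} if $R\in W$. In the constrained case this means that $\p_t\phi^{(1)}+\p_x\phi^{(2)}=0$, that is, $(\phi^{(1)},\phi^{(2)})=\nabla^\perp\Theta:=(\p_x\Theta,-\p_t\Theta)$ for some $\Theta$. If $R=0$, then $u$ solves \eqref{cons}.

Fix a compact convex set $K'\subset\V$ whose interior contains $K$. Constants may depend on $K'$.

\subsection{The wave profile}
We need an almost square wave with a fixed period and an adjustable speed.

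\begin{lemma}\label{lemZ}
For integers $N,Q\ge1$ there is a smooth function $Z(t,x;\sigma)$, with period $1$ in $t$ and period $1/N$ in $x$, such that $g=\p_xZ$ satisfies, uniformly for bounded $\sigma$,
\begin{gather*}
|Z|,|g|\le1,\qquad\int_0^1g^2\,dx=1+O(Q^{-1/2}),\\
|(\p_t+\sigma\p_x)Z|\lesssim 1/N,\qquad|(\p_t+\sigma\p_x)g|\lesssim Q.
\end{gather*}
The derivatives of $Z$ of order $m\geq1$ in $(t,x,\sigma)$ are $O((QN)^{m-1})$.
\end{lemma}
\begin{proof}
Let
\[
Z_0(t,x;\sigma)=\frac1N\min_{k\in\Z}\big[\dist(Nx-kt,\Z)+|N\sigma-k|\big].
\]
Every minimizing $k$ has $|N\sigma-k|\le1$. So $Z_0$ is uniformly Lipschitz, and $|(\p_t+\sigma\p_x)Z_0|\le1/N$ a.e. As a function of $x\in\T$ it has slopes $\pm1$ and $O(N)$ corners.

Let $Z$ be the mollification of $Z_0$ in all three variables at scale $1/(QN)$. Then $(\p_t+\sigma\p_x)Z$ is an average of quantities of size $O(1/N)$, and each further $x$-derivative costs a factor $O(QN)$. Only the claim on $\int g^2$ remains.

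Let $D(x)$ be the difference between $Z_0(t,x;\sigma)$ and one of the translates used in the mollification. Then
\[
\int_\T|D'|^2\le\|D\|_\infty\,\mathrm{TV}(D')\lesssim 1/Q.
\]
Hence $\|g-\p_xZ_0\|_{L^2(\T)}\lesssim Q^{-1/2}$.
\end{proof}

\subsection{First and second order corrections}

\begin{proposition}\label{propcell}
There are $\gamma,\kappa\in(0,1)$ and $M\ge1$ with the following property. For every small $a>0$ there is a smooth map $\Psi(y;u,z,\zeta)\in\R^n$, defined for $y\in\T^2$, $u\in K'$, $z\in W$ with $|z|\le\gamma$, and $\zeta\in[0,1]$, such that $|\p_x\Psi|\lesssim a$ and
\begin{equation}\label{cell}
\p_t\Psi+f(u+\p_x\Psi)-f(u)=a^2\zeta^2\big(h\,e(u)+z\big)+O(a^{2+\kappa}),
\end{equation}
where $h$ is a scalar function with $\gamma\le h\le1/\gamma$.

In the constrained case, $(\Psi^{(1)},\Psi^{(2)})=\nabla^\perp\Theta$ with $\Theta$ periodic. Both $\Psi$ and $\Theta$ vanish for $\zeta=0$, and their $C^3$ norms in all variables are at most $a^{-M}$.
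\end{proposition}

\begin{proof}
\emph{Step 1. The waves.} By (C2) there is a smooth $d(u,z)\in\R^n$, affine in $z$, with
\[
\sum_jd_j\bb_j=e+z,\qquad d(u,0)=c(u).
\]
For small $|z|$ the $d_j$ are bounded below by a positive constant. Set
\[
Q=\lceil a^{-1/(2n+2)}\rceil,\qquad N_j=\lceil1/a\rceil\,Q^{2j+1}\quad(0\le j\le n),\qquad L=1/N_0.
\]
For $1\le j\le n$, let $Z_j$ and $g_j$ be given by Lemma \ref{lemZ} with $N=N_j$ and $\sigma=\Lambda_j(u)$. Define
\[
h=\prod_jh_j,\qquad h_j=1+\frac{\Gamma_{jj}d_j}{\lev_j\cdot e}\,(g_j^2-1).
\]
The factor $h_j$ lies between $1$ and $1-\Gamma_{jj}d_j/(\lev_j\cdot e)$. For $z=0$ the last number is positive, by (C1). So $\gamma\le h\le1/\gamma$ for $|z|\le\gamma$, if $\gamma$ is small.

\emph{Step 2. Averages along characteristics.} Let
\[
F=\frac12\sum_{j,k}\sqrt{d_jd_k}\,g_jg_k\,D^2f(\rev_j,\rev_k)-(he+z).
\]
We claim that
\begin{equation}\label{avg}
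\frac1L\int_0^L\lev_i\cdot F(t-s,x-\Lambda_is)\,ds=O(Q^{-1/2}).
\end{equation}
For $0\le s\le L$, Lemma \ref{lemZ} gives
\[
g_j(t-s,x-\Lambda_is)=g_j\big(t,x+(\Lambda_j-\Lambda_i)s\big)+O(LQ),
\]
and $LQ\le a$. The main term is constant in $s$ if $j=i$. If $j\ne i$, it has a period comparable to $1/N_j$ and Lipschitz constant $O(QN_j)$.

Now $F$ is a polynomial in the $g_j$, of degree at most two in each. In every monomial we replace the factors with $j\ne i$ by their means, starting from the largest $j$. Each replacement changes the average by
\[
O\big(QN_{j-1}/N_j+1/(LN_j)\big)=O(1/Q).
\]
So, up to $O(Q^{-1/2})$, we may replace $g_j$ by $0$ and $g_j^2$ by $1$ for all $j\ne i$. What is left is
\[
\lev_i\cdot(e+z)+\Gamma_{ii}d_i(g_i^2-1)-h_i\,\lev_i\cdot e-\lev_i\cdot z=0.
\]
This proves \eqref{avg}.

\emph{Step 3. The corrector.} Put
\[
\chi_i(t,x)=\int_0^L\Big(1-\frac sL\Big)\lev_i\cdot F(t-s,x-\Lambda_is)\,ds .
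\]
By \eqref{avg}, $(\p_t+\Lambda_i\p_x)\chi_i=\lev_i\cdot F+O(Q^{-1/2})$. Also $a|\p_x\chi_i|\lesssim aLQN_n\lesssim1/Q$. Define
\[
\Psi=a\zeta\sum_j\sqrt{d_j}\,Z_j\rev_j-a^2\zeta^2\sum_i\chi_i\rev_i .
\]
Then $|\p_x\Psi|\lesssim a$ and
\begin{align*}
\p_t\Psi+Df(u)\p_x\Psi&=-a^2\zeta^2F+O(a^2Q^{-1/2}),\\
\tfrac12D^2f(u)(\p_x\Psi,\p_x\Psi)&=a^2\zeta^2(F+he+z)+O(a^2/Q).
\end{align*}
This gives \eqref{cell} with error $O(a^{2+2\kappa})$, where $\kappa=1/(8n+8)$. Every derivative of $\Psi$ is bounded by a power of $1/a$.

\emph{Step 4. The constrained case.} The first component of \eqref{cell} shows that
\[
D:=\p_t\Psi^{(1)}+\p_x\Psi^{(2)}=O(a^{2+2\kappa}).
\]
By interpolation, $\|D\|_{C^\alpha(\T^2)}\lesssim a^{2+\kappa}$ for some fixed small $\alpha>0$. Subtract from $(\Psi^{(1)},\Psi^{(2)})$ its mean and $\nabla\Delta^{-1}D$. The result is $\nabla^\perp\Theta$ with $\Theta$ periodic and of mean zero. By the Schauder estimate, $\nabla\Psi$ has changed by $O(a^{2+\kappa})$. So \eqref{cell} still holds, and so do polynomial bounds on the derivatives.
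\end{proof}

\section{Induction argument and convergence}\label{secind}
Choose $\theta\in[\frac9{10},1)$ such that
\begin{equation}\label{theta}
(1-\gamma^2/2)(2-\theta)<\theta .
\end{equation}
The error will be kept in multiples of the convex set
\[
\mathcal K(u)=\big\{s\,e(u)+z:\ 1\le s\le2,\ z\in W,\ z\perp e(u),\ |z|\le\gamma(1-\theta)\big\}.
\]
We say that a point is \emph{well inside} $\mathcal K(u)$ if it belongs to this set and its distance to the boundary, relative to $W$, exceeds a fixed positive constant.

Let $\delta_k=\delta_0\theta^k$ and $a_k=\sqrt{\delta_k}$. We take $\delta_0$ small, and $\eta$ a small multiple of $\delta_0$. Let $t_0=\min(T,1)$, and choose $0<t_{k+1}\le t_k/4$ with $\oin(t_k)\le\eta\theta^k$.

\subsection{The first subsolution}
Let $s(t)$ be linear on each $[t_{k+1},t_k]$, with $s(t_k)=\frac32\delta_k$, and constant for $t\ge t_0$. Let $\phi_{\rm in}$ be a primitive of $\uin$. For $\xi\in\R$ define
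\[
P_\xi(t,x)=\phi_{\rm in}(\xi)+(x-\xi)\uin(\xi)-tf(\uin(\xi))-e(\uin(\xi))\int_0^ts .
\]
If $|\xi-x|,|\xi'-x|\le t$, then $|\nabla^j(P_\xi-P_{\xi'})(t,x)|\lesssim t^{1-j}\oin(t)$ for $j=0,1$. Put
\[
\phi_0(t,x)=\int\varphi_t(x-\xi)P_\xi(t,x)\,d\xi .
\]
The derivatives of the kernel have integral zero. Therefore
\begin{equation}\label{start}
u_0=\uin+O(\oin(t)),\qquad R_0=s(t)e(u_0)+O(\oin(t)),\qquad|\nabla^2\phi_0|\lesssim1/t .
\end{equation}
In particular $\phi_0$ is $C^1$ up to $t=0$, where it equals $\phi_{\rm in}$.

In the constrained case we define the first two components differently. Write $(P^{(1)}_\xi,P^{(2)}_\xi)=\nabla^\perp\Theta_\xi$ with $\Theta_\xi(0,\xi)=\int_0^\xi\phi_{\rm in}^{(1)}$. Taylor's formula gives $|\nabla^j(\Theta_\xi-\Theta_{\xi'})|\lesssim t^{2-j}\oin(t)$ for $j\le2$, with $\xi,\xi'$ as above. We take
\[
(\phi_0^{(1)},\phi_0^{(2)})=\nabla^\perp\int\varphi_t(x-\xi)\Theta_\xi(t,x)\,d\xi,
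\]
and \eqref{start} follows in the same way. The gradient of $\phi_0$ is periodic, because $\Theta_{\xi+1}(t,x+1)-\Theta_\xi(t,x)$ is an affine function independent of $\xi$.

Thus $\phi_0$ is a subsolution. By \eqref{start}, $R_0\in\delta_0\mathcal K(u_0)$ for $t\ge t_0$, and
\begin{equation}\label{layer}
R_0/\delta_k\ \text{ and }\ R_0/\delta_{k+1}\ \text{ are well inside }\mathcal K(u_0)\ \text{ for }t_{k+1}\le t\le t_k .
\end{equation}

\subsection{Iteration}
We construct subsolutions $\phi_k$, with $u_k\in K'$, and increasing numbers $\lambda_k\ge1/t_{k+1}$, such that
\begin{equation}\label{ind}
\begin{cases}
\phi_k=\phi_0&\text{for }t\le t_k,\\
R_k\in\delta_k\mathcal K(u_k)\ \text{ and }\ \mathrm{Lip}(\nabla\phi_k)\le\lambda_k&\text{for }t\ge t_{k+1}.
\end{cases}
\end{equation}
For $k=0$ this holds with any large $\lambda_0$.

Assume \eqref{ind}, and let $a=a_k$. For $t\ge t_{k+1}$ write $R_k=a^2(se(u_k)+z)$ as in the definition of $\mathcal K$. Let $\chi(t)$ increase linearly from $0$ at $2t_{k+1}$ to $1$ at $t_k$, and be constant on either side. The parameters
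\[
p(y)=\Big(u_k,\ \frac z{s-\theta},\ \chi\sqrt{\gamma(s-\theta)/2}\Big)
\]
lie in the convex set allowed by Proposition \ref{propcell}, and $\mathrm{Lip}\,p\lesssim\lambda_k/a^2$. Extend $p$ constantly in time outside $[t_{k+1},T]$, and mollify it in space-time at scale $a^4/\lambda_k$. The result $\tilde p$ satisfies
\[
|\tilde p-p|\lesssim a^2,\qquad|\nabla^j\tilde p|\lesssim(\lambda_k/a^4)^j,
\]
and its last component vanishes for $t\le t_{k+1}$. With $N=\lceil\lambda_ka^{-M-7}\rceil$, set
\[
\phi_{k+1}(y)=\phi_k(y)+N^{-1}\Psi(Ny;\tilde p(y)).
\]
In the constrained case, the first two components of the increment are replaced by $N^{-2}\nabla^\perp[\Theta(Ny;\tilde p(y))]$. Then $\phi_{k+1}$ is a subsolution, equal to $\phi_0$ for $t\le t_{k+1}$.

A derivative that falls on $\tilde p$ instead of $Ny$ gains a factor $a^{M+3}$. Hence
\[
\nabla(\phi_{k+1}-\phi_k)=(\nabla_y\Psi)(Ny;\tilde p)+O(a^3),
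\]
and we can take $\lambda_{k+1}$ so that
\begin{equation}\label{incr}
|u_{k+1}-u_k|\lesssim a,\qquad|\phi_{k+1}-\phi_k|\lesssim\frac a{\lambda_k},\qquad\lambda_{k+1}\lesssim\frac{\lambda_k}{a^{2M+7}}+\frac1{t_{k+2}} .
\end{equation}
Since $\sum a_k\lesssim\sqrt{\delta_0}$, we have $u_{k+1}\in K'$.

By \eqref{cell}, for $t\ge t_{k+1}$,
\[
R_{k+1}=(1-\chi^2)R_k+\chi^2a^2\big(s'e(u_k)+z'\big)+O(a^{2+\kappa}),
\]
where $s'=\theta+(1-\gamma h/2)(s-\theta)$ and $z'=(1-\gamma/2)z$. By \eqref{theta},
\[
\theta<\theta+\frac{1-\theta}2\le s'\le\theta+(1-\gamma^2/2)(2-\theta)<2\theta,\qquad1-\gamma/2<\theta .
\]
So $(s'e+z')/\theta$ is well inside $\mathcal K(u_k)$. Where $\chi<1$, the same is true of $R_k/\delta_{k+1}$, by \eqref{layer}. Moreover $R_{k+1}\in W$ and $e(u_{k+1})=e(u_k)+O(a)$. By convexity, and because $\delta_0$ is small, $R_{k+1}\in\delta_{k+1}\mathcal K(u_{k+1})$ for $t\ge t_{k+1}$. On $[t_{k+2},t_{k+1}]$ this follows from \eqref{layer}. The induction is complete.

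\subsection{Convergence and non-uniqueness}
By \eqref{incr}, $\phi_k$ and $u_k$ converge uniformly to some $\phi$ and $u$. Also $R_k\to0$ uniformly. So $u$ is a continuous solution with initial value $\uin$.

The solution $u$ determines $\phi$, through $\p_t\phi=-f(u)$ and $\phi(0,\cdot)=\phi_{\rm in}$. Since $R_0\ne0$, we have
\[
0<\|\phi-\phi_0\|_\infty\lesssim1/\lambda_0 .
\]
Letting $\lambda_0\to\infty$ gives infinitely many different solutions.

If $\uin$ is H\"older continuous, $(t_k)$ can be taken geometric. Then \eqref{incr} gives $\lambda_k\le C e^{Ck^2}$. We have $|u-u_k|\lesssim a_k$ everywhere, and $|u_k-\uin|\lesssim\delta_k$ for $t\le t_k$. Hence
\[
|u(y)-u(y')|\lesssim a_k+\lambda_k|y-y'|\qquad\text{for all }k.
\]
Taking for $k$ the integer part of a small multiple of $\sqrt{|\log|y-y'||}$ gives \eqref{mod1}. This proves Theorem \ref{thmA}. \qed

\section{A maximum principle along characteristics}\label{sectube}

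\subsection{Notation}
In this section and the next, $n=2$, $\Gamma_{11},\Gamma_{22}>0$, and $u$ is a fixed continuous solution on $[0,T]$. Constants may depend on $f$, $E$ and the range of $u$. Let $\p_x\phi=u$ and $\p_t\phi=-f(u)$. We write $g^r=\varphi_r*g$ for convolution in $x$, and set
\[
\psi_r=\phi-\phi^r,\qquad R_r=f(u)^r-f(u^r),\qquad V_r(t,x)=\inf_{c\in\R^2}\fint_{x-r}^{x+r}|u(t,\cdot)-c|^2 .
\]
Thus $|\psi_r|/r$ measures the amplitude of $u$ at the scale $r$, and $V_r$ measures the energy at all scales below $r$. For an entropy pair $(S,q_S)$ we use the relative quantities
\begin{align*}
S(u|U)&=S(u)-S(U)-\nabla S(U)(u-U),\\
q_S(u;U)&=q_S(u)-q_S(U)-\nabla S(U)(f(u)-f(U)),
\end{align*}
and we define $f(u|U)$ like $S(u|U)$. Recall that $D^2S(\rev_1,\rev_2)=0$.

Cases (b) and (c) are treated together. At a base state $\bar u$, let $\tilde\Gamma_{ii}=\Gamma_{ii}$ and
\[
\tilde\Gamma_{ij}=\Gamma_{ij}+\tfrac12\beta_i(\Lambda_j-\Lambda_i)D^2E(\rev_j,\rev_j),\qquad j\ne i .
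\]
In case (b) we choose the constants $\beta_i$ so that $\tilde\Gamma_{ij}=-\Gamma_{ii}/2$, and we let $\mu=-\p_tE(u)-\p_xG(u)\ge0$. In case (c) we set $\beta_i$, $E$, $G$ and $\mu$ equal to zero. In both cases
\begin{equation}\label{Mmatrix}
\tilde\Gamma_{12},\tilde\Gamma_{21}<0,\qquad\text{and all entries of }\tilde\Gamma^{-1}\text{ are positive.}
\end{equation}

We compute as if $\mu$ were a continuous function. To justify this, fix all parameters and replace $(E(u),G(u),\mu)$ by a space-time mollification. Since $u$ is continuous, the pointwise inequalities below are affected by errors that tend uniformly to zero with the mollification scale.

We state everything for the first family. The second is treated by exchanging the indices.

\subsection{A scalar lemma}

\begin{lemma}\label{lemscalar}
Let $\Psi(t,Y)$ be $C^1$ on $[0,\tau]\times[-2r,2r]$, and let $F(t,Y)\ge0$ and $\mathcal E(t)\ge0$ be continuous. Assume that
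\[
\p_t\Psi\le-c(\p_Y\Psi)^2+F+\mathcal E,\qquad\text{and}\qquad\p_t\Psi\ge-\mathcal E\ \text{ wherever }\p_Y\Psi=0 .
\]
Let $\nu_\pm\le C/r$ be probability densities supported on the two sides of a point $Y_0$. If $\Psi(0,Y_0)\ge P+\int\Psi(0,\cdot)\nu_\pm$ for both signs, then
\[
P\lesssim\frac{r^2}\tau+\mathcal N,\qquad\mathcal N:=\int\mathcal E\,dt+\frac1r\iint F .
\]
\end{lemma}
\begin{proof}
We may assume that $\mathcal N$ is less than a small multiple of $P$. Choose points $Y_-<Y_0<Y_+$ at which $\Psi(0,Y)+\int F(t,Y)\,dt$ is at most its $\nu_\pm$-average. Let $m(t)=\max_{[Y_-,Y_+]}\Psi(t,\cdot)$, and normalize $m(0)=0$. The first inequality gives
\[
\Psi(t,Y_\pm)\le-P+O(\mathcal N)\le-3P/4.
\]
While $m>-3P/4$ the maximum is interior, so $m'\ge-\mathcal E$ a.e. Hence $m\ge-P/4$ on $[0,\tau]$.

Let $A(t)=\int_{Y_-}^{Y_+}(\Psi+3P/4)_+\,dY$. Then $A(0)\le3Pr$, and by Cauchy--Schwarz
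\[
A'\le-\frac{cP^2}{16r}+\int F\,dY+4r\mathcal E .
\]
Since $A(\tau)\ge0$, we get $\tau P^2/r\lesssim Pr$.
\end{proof}

\subsection{Two entropies}

\begin{lemma}\label{lement}
Near each state $\bar u$ there are entropy pairs $(\eta,q)$ and $(m,p)$ such that $\eta(\bar u)=0$, $\nabla\eta(\bar u)=\lev_1(\bar u)$, $m(\bar u)=1$, and, with $\sigma=p/m$,
\begin{equation}\label{kin}
\sigma=\Lambda_1\ \text{ on }\{\eta=0\},\qquad q-\sigma\eta=\varkappa\,\eta^2\quad\text{with }\varkappa>0\text{ smooth}.
\end{equation}
Locally they depend smoothly on $\bar u$. Moreover
\begin{equation}\label{hess}
(\Lambda_2-\Lambda_1)D^2\eta(\rev_2,\rev_2)=-2\Gamma_{12}\quad\text{at }\bar u .
\end{equation}
\end{lemma}
\begin{proof}
Take Riemann coordinates $(w_1,w_2)$ vanishing at $\bar u$, such that $\p_i=\p/\p w_i$ is a positive multiple of $\rev_i$. Entropy pairs solve $\p_iq=\Lambda_i\p_i\eta$. Eliminating $q$ gives a linear hyperbolic equation, and by the Goursat problem an entropy may be prescribed on the two axes \cite[Chapter XII]{Da}.

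Take $\eta=0$ on $\{w_1=0\}$, $\eta$ linear on $\{w_2=0\}$ with the required slope, and $q(\bar u)=0$. Take $m=1$ on $\{w_2=0\}$, let $m$ solve $\p_2(\Lambda_1m)=\Lambda_2\p_2m$ on $\{w_1=0\}$, and let $p(\bar u)=\Lambda_1(\bar u)$. On $\{w_1=0\}$ we then have $q=0$ and $p=\Lambda_1m$. The function $\Pi=qm-p\eta$ satisfies
\[
\p_1\Pi=(\Lambda_1m-p)\p_1\eta+(q-\Lambda_1\eta)\p_1m .
\]
So $\Pi=\p_1\Pi=0$ and $\p_1^2\Pi=m\,\p_1\eta\,\p_1\Lambda_1>0$ on $\{w_1=0\}$. This gives \eqref{kin}.

Finally, $q-\Lambda_1(\bar u)\eta$ vanishes on $\{w_1=0\}$ and has a critical point at $\bar u$. So its Hessian there vanishes on $(\rev_2,\rev_2)$. Since $D^2q=D^2\eta\,Df+\nabla\eta\cdot D^2f$, this is \eqref{hess}.
\end{proof}

\subsection{The estimate in a tube}
Fix $y_0=(t_0,x_0)$ and a small $r$. Let $\varphi_\pm$ be the restrictions of $2\varphi_r(\cdot-x_0)$ to the two sides of $x_0$, and define
\[
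\bar u=\frac{\int\phi(t_0,x)(\varphi_+-\varphi_-)\,dx}{\int x\,(\varphi_+-\varphi_-)\,dx},\qquad P=\lev_1(\bar u)\cdot\psi_r(y_0).
\]
The state $\bar u$ is a weighted average of $u(t_0,\cdot)$ over $[x_0-r,x_0+r]$. It is chosen so that $\Phi(x)=\lev_1(\bar u)\cdot(\phi(t_0,x)-x\bar u)$ satisfies
\begin{equation}\label{bump}
\Phi(x_0)-\int\Phi\,\varphi_\pm=P\qquad\text{for both signs.}
\end{equation}
Take the entropies of Lemma \ref{lement} at $\bar u$, and solve
\[
\dot X=\sigma(u^r(t,X)),\qquad X(t_0)=x_0 .
\]

\begin{proposition}\label{proptube}
There are $\tau_0>0$, depending on the modulus of continuity of $u$, and $C_0\ge1$, such that the following hold for $r,\tau\le\tau_0$.
\begin{enumerate}[label=\rm(\roman*)]
\item Let $I=[t_0,t_0+\tau]$ if $P\ge0$, and $I=[t_0-\tau,t_0]$ if $P<0$. Suppose $I\subset(0,T)$, and let $\omega$ be the modulus of continuity in $x$ of $u$ on $I\times\T$. Then, for $0<\rho\le r$,
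\[
|P|\lesssim\frac{r^2}\tau+r\omega(r)^2+\tau\omega(\rho)^2\Big(1+\frac{r\omega(\rho)}\rho\Big).
\]
\item Assume {\rm(b)} or {\rm(c)}. Let $J\ge1$, let $\ep>0$ be small depending on $J$, and let $\rho=\ep r$ and $\tau=Jr/\ep$. Suppose that $[t_0-2\tau,t_0+2\tau]\subset(0,T)$, and that $|\psi_{r'}|\le\ep r'$ at these times for all $r'\le r$. Then, with a constant independent of $J$,
\[
|P|\lesssim\ep r\Big(\frac1J+J\mathcal A(y_0)\Big),\qquad\mathcal A(y_0):=\frac1{\ep^2}\fint_{\mathcal T(y_0)}V_\rho,
\]
where $\mathcal T(y_0)=\{|t-t_0|\le2\tau,\ |x-X(t)|\le C_0r\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on the intervals $H(t)=[X(t)-3r,X(t)+3r]$. Put $U=u^\rho$, $v=u-U$ and $v_i=\lev_i(U)\cdot v$. If $\tau_0$ is small, $u$ and $U$ stay as close to $\bar u$ as we wish.

\emph{Step 1. Two approximate conservation laws.} Let $\beta=0$ in (i) and $\beta=\beta_1$ in (ii). With $S=\eta-\beta E$, define
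\begin{align*}
\tilde\eta&=\eta(u)-S(u|U),&\tilde q&=q(u)-q_S(u;U),\\
\tilde m&=m(u)-m(u|U),&\tilde p&=p(u)-p(u;U).
\end{align*}
By Lemma \ref{lemA2},
\[
\p_t\tilde\eta+\p_x\tilde q=\pi_S-\beta\mu,\qquad\p_t\tilde m+\p_x\tilde p=\pi_m .
\]
Let $\mathcal E_0(t)$ be the supremum of $|\int_{H'}(\pi_S-\beta\mu)|+|\int_{H'}\pi_m|$ over the intervals $H'\subset H(t)$.

The relative quantities are $O(|v|^2)$. So \eqref{kin} gives
\begin{equation}\label{coerc}
\tilde q-\tilde p\tilde\eta/\tilde m\ge c\tilde\eta^2-C|v|^2,\qquad|\tilde q|\lesssim|\tilde\eta|+|v|^2 .
\end{equation}
In (ii) we also have
\begin{equation}\label{sign}
\tilde q\le C|\tilde\eta|+C|\eta(U)|^3 .
\end{equation}
To see this, note that $|q(u)|\lesssim|\eta(u)|$ and $q(u)-\Lambda_1(u)\eta(u)=O(\eta(u)^2)$, by \eqref{kin}. Since $\eta(u)=\tilde\eta+O(|v|^2)$, it follows that $q(u)-\Lambda_1(U)\eta(u)=O(|\tilde\eta|+|v|^3)$. Expanding the relative quantities, we find
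\[
\tilde q=-\tfrac12\big[(\Lambda_2-\Lambda_1)D^2S(\rev_2,\rev_2)\big](U)\,v_2^2+O(|\tilde\eta|+|v|^3).
\]
By \eqref{hess} the coefficient of $v_2^2$ is close to $\tilde\Gamma_{12}<0$. Expanding $\eta(u)-\eta(U)$ gives $|v_1|\lesssim|\tilde\eta|+|\eta(U)|+|v_2|$. The term $|v_2|^3$ is absorbed, and \eqref{sign} follows.

\emph{Step 2. Lagrangian coordinates.} Define
\[
\Psi(t,x)=\int\varphi_r(x'-X(t))\int_{x'}^x\tilde\eta(t,\cdot)\,dx'-\int_{t_0}^t(\tilde q-\dot X\tilde\eta)^r(s,X(s))\,ds,
\]
and define $Y(t,x)$ in the same way from $(\tilde m,\tilde p)$. These functions are $C^1$, and
\[
\p_x\Psi=\tilde\eta,\quad\p_t\Psi=-\tilde q+O(\mathcal E_0),\qquad\p_xY=\tilde m,\quad\p_tY=-\tilde p+O(\mathcal E_0).
\]
By the choice of $X$, $(\tilde p-\dot X\tilde m)^r=O\big(V_r+(|v|^2)^r\big)$ at $(t,X(t))$. Suppose that, over the time interval in use,
\begin{equation}\label{drift}
\int\big(V_r+(|v|^2)^r\big)(t,X(t))\,dt\le c_0r
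\end{equation}
with $c_0$ small. Since $\tilde m$ is close to $1$, we get $|Y-(x-X)|\le r/4$ on $H(t)$. So $(t,Y)$ are coordinates, and they cover $|Y|\le2r$. In these coordinates
\[
\p_Y\Psi=\tilde\eta/\tilde m,\qquad\p_t\Psi=-(\tilde q-\tilde p\tilde\eta/\tilde m)+O(\mathcal E_0).
\]
We apply Lemma \ref{lemscalar} to $\Psi(t_0+t,Y)$ if $P\ge0$, and to $-\Psi(t_0-t,Y)$ if $P<0$. The densities $\nu_\pm$ are the images of $\varphi_\pm$. With $\mathcal E$ and $F$ as chosen below, \eqref{bump} gives
\begin{equation}\label{main}
|P|\lesssim r^2/\tau+\mathcal N+\operatorname{osc}_{H(t_0)}\big(\Psi(t_0,\cdot)-\Phi\big).
\end{equation}

\emph{Step 3. Proof of {\rm(i)}.} We may assume that $\tau\omega(r)^2/r$ is small. Otherwise we replace $\tau$ by a small multiple of $r/\omega(r)^2$, which only adds $Cr\omega(r)^2$ to the bound. Then \eqref{drift} holds. By \eqref{coerc} and Lemma \ref{lemA2} we can take
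\[
F=0,\qquad\mathcal E=C\omega(\rho)^2+Cr\omega(\rho)^3/\rho.
\]
The oscillation in \eqref{main} is $O(r\omega(r)^2)$. This proves (i).

\emph{Step 4. Proof of {\rm(ii)}.} Since $|P|\lesssim\ep r$, we may assume $\mathcal A\le1$. Let $L=|\log\ep|$. By Lemma \ref{lemA1}, $|U-u^r(t,X)|\lesssim\ep L$ on $H(t)$, and
\[
\int\fint_{H(t)}|v|^2\,dt\lesssim\tau\ep^2\mathcal A .
\]
So the left side of \eqref{drift} is $O(\tau\ep^2L^2)=O(J\ep L^2r)$, and \eqref{drift} holds.

Writing $\phi=\phi^r+\psi_r$ in the definition of $\bar u$ gives
\begin{equation}\label{ubar}
|\bar u-u^r(y_0)|\lesssim\ep .
\end{equation}
By \eqref{kin}, $\nabla q-\sigma\nabla\eta=O(|\eta|)$. Hence, along $X$,
\[
\Big|\frac d{dt}\eta(u^r)\Big|=\big|(\sigma\nabla\eta-\nabla q)\p_xu^r-\nabla\eta\,\p_xR_r\big|\lesssim\frac\ep r|\eta(u^r)|+\frac{V_r}r .
\]
Gronwall's lemma gives $|\eta(U)|\le C_J\ep L^2$ on $H(t)$. By \eqref{coerc} and \eqref{sign} we can take
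\[
F=C|v|^2,\qquad\mathcal E=C\mathcal E_0+C_J\ep^3L^6 .
\]
Cover the region swept by $H(t)$ with boundedly overlapping squares of side $r=\rho/\ep$. Their doubles lie in $\mathcal T(y_0)$ if $C_0$ is large. Lemma \ref{lemA2} then gives
\[
\int\mathcal E_0\,dt+|\beta|\int_{H(t_0)}|v(t_0,\cdot)|^2\lesssim\frac1r\iint_{\mathcal T(y_0)}V_\rho\lesssim\tau\ep^2\mathcal A .
\]
Finally, at time $t_0$,
\[
\p_x(\Psi-\Phi)=\eta(U|\bar u)+(\nabla\eta(U)-\nabla\eta(\bar u))\,\p_x\psi_\rho+\beta E(u|U).
\]
Integrating the middle term by parts, we bound the oscillation in \eqref{main} by $C(r\ep^2L^2+\tau\ep^2\mathcal A)$. Altogether
\[
|P|\lesssim\ep r\big(1/J+J\mathcal A+C_J\ep L^6\big),
\]
which proves (ii).
\end{proof}

\section{Regularity and uniqueness}\label{secreg}

\subsection{Regularity in case (a)}\label{seca}
We first show that
\begin{equation}\label{sum}
\sum_{j\ge0}\big[\Omega\big(r_j\Omega(r_j)\big)+\Omega(r_j)^2\big]=o(\Omega(r))\quad\text{as }r\to0,\qquad r_j=2^{-j}r .
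\end{equation}
Write $\Omega(e^{-s})=e^{-L(s)}$ with $L(s)=\sqrt{s\log s}$. Then $L(s+L(s))=L(s)+\frac12\log s+O(1)$. So the term with $r_j=e^{-s}$ is $O(s^{-1/2}e^{-L(s)})=o(L'(s)e^{-L(s)})$. Comparison with an integral gives \eqref{sum}.

On a compact interval in $(0,T)$ we have $\omega\le A_0\Omega$ at small scales. Suppose that, on some subinterval, $\omega(r)\le A\Omega(r)$ for all $r\le\bar r$, where $A\le A_0$ and $\bar r$ is small. Apply Proposition \ref{proptube}(i) to both families, with
\[
\rho=r\Omega(r),\qquad\tau=\frac r{A\Omega(\rho)}\le\frac{\bar r^{3/4}}A .
\]
Provided $\bar r^{3/4}/A\le\tau_0$, and after shortening the interval by this amount at each end, we get
\[
|\psi_r|/r\le C(A_0)\,A\,\big[\Omega(r\Omega(r))+\Omega(r)^2\big],\qquad r\le\bar r .
\]
By \eqref{A4} and \eqref{sum}, $\omega(r)\le\frac A2\Omega(r)$ for $r\le\bar r$ on the shorter interval, if $\bar r$ is small depending only on $A_0$.

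Iterate with $A=2^{-k}A_0$ and $\bar r=4^{-k}\bar r_0$. The total loss of time is $O(\bar r_0^{3/4}/A_0)$, which is arbitrarily small. We conclude that
\[
\omega(r)=O(r^{1/2}\Omega(r))=o(r^{1/2})
\]
on every compact subinterval of $(0,T)$.

Now use Proposition \ref{proptube}(i) again, with $\rho\to0$. Take $\tau=\min(\tau_0,\frac{T-t_0}2)$ forward and $\tau=\min(\tau_0,\frac{t_0}2)$ backward. This gives
\[
-\frac C{t_0}-o(1)\le\frac{\lev_i(\bar u)\cdot\psi_r(y_0)}{r^2}\le\frac C{T-t_0}+o(1)
\]
locally uniformly as $r\to0$. On the other hand, $\psi_r/r^2\to-\frac12\big(\int x^2\varphi\big)\p_xu$ in distributions, and $\bar u\to u(y_0)$ uniformly. This proves \eqref{oleinik}. The equation then bounds $\p_tu$.

\subsection{The energy of small scales}
Assume (b) or (c). For an interval $I\subset(0,T)$, let $\mathcal P(\ep,\bar r,I)$ be the statement that, for all $r\le\bar r$,
\[
|\psi_r|\le\ep r\ \text{ on }I\times\R,\qquad\fint_QV_r\le\ep^2\ \text{ for all squares }Q\subset I\times\R\text{ of side }r/\ep .
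\]
Squares have sides parallel to the axes, and $\lambda Q$ denotes the concentric dilate of $Q$.

\begin{lemma}\label{lemH}
Consider a sequence of data $(\ep,r,I,Q)$ for which $\mathcal P(\ep,r,I)$ holds. Suppose that $Q$ is a square of side at least $r/\ep$, that $10Q\subset I\times\R$, and that $\ep$ and the side of $Q$ tend to $0$. Then
\[
\fint_{4Q}|\psi_r|=o(\ep r)\qquad\Longrightarrow\qquad\fint_QV_r=o(\ep^2).
\]
\end{lemma}
\begin{proof}
Put $U=u^r$, $v=u-U$, $v_i=\lev_i(U)\cdot v$ and $\psi=\psi_r$. Let $\bar u$ be the value of $u$ at the center of $Q$, so that $u=\bar u+o(1)$ on $10Q$. Let $\chi$ be a cutoff supported in $2Q$, equal to $1$ on $\frac32Q$, with $|\nabla\chi|\lesssim\ep/r$. Write $\langle g\rangle=|Q|^{-1}\iint\chi g$.

By Lemma \ref{lemA1}, the averages of $|v|^2$ and $V_{2r}$ over $4Q$ are $O(\ep^2)$. By \eqref{A3} and the hypothesis,
\begin{equation}\label{gradU}
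r|\p_xU|\lesssim\ep,\qquad\fint_{3Q}r^2|\p_xU|^2=o(\ep^2).
\end{equation}
Here the tail of the kernel in \eqref{A3} is negligible, since $Q$ is much larger than $r$. By Poincar\'e's inequality it now suffices to prove $\langle|v|^2\rangle=o(\ep^2)$.

\emph{Step 1. A potential for the small scales.} Let $k$ be the compactly supported primitive of $\delta_0-\varphi$, so that $\psi=k(\cdot/r)*u$. It is odd. Set
\[
\Psi=\big(\lev_1(U)-\beta_1\nabla E(U)\big)\cdot\psi+\beta_1\,k(\cdot/r)*E(u).
\]
Then $|\Psi|\lesssim|\psi|+|\beta_1|rV_r$. In case (b), \eqref{A7} on squares of side $r/\ep$ gives the pointwise bound $V_r\lesssim\ep$ on $4Q$. We claim that $N(t,x)=\sup_{|h|\le r}(|\psi|+|\Psi|)(t,x+h)$ satisfies
\begin{equation}\label{Nsmall}
N\lesssim\ep r\ \text{ on }2Q,\qquad\fint_{2Q}N=o(\ep r).
\end{equation}
The first bound is clear. For the second, recall that $\p_x\psi=v$. For every $\delta\in(0,1)$,
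\[
\sup_{|h|\le r}|\psi(x+h)|\le\frac1{\delta r}\int_{x-2r}^{x+2r}|\psi|+\Big(\delta r\int_{x-2r}^{x+2r}|v|^2\Big)^{1/2},
\]
and the right side has average $o(\ep r)/\delta+O(\sqrt\delta\,\ep r)$. The term $rV_r$ contributes $O(\ep^2r)$.

Define
\begin{align*}
B(u,U)&=\lev_1(U)\cdot f(u|U)+\beta_1\big[G(u;U)-\Lambda_1(U)E(u|U)\big],\\
\bar B(t,x)&=\int\varphi_r(x-x')B\big(u(t,x'),U(t,x)\big)\,dx' .
\end{align*}
For a bounded constant $b$,
\begin{equation}\label{Bexp}
B=\tilde\Gamma_{11}v_1^2+b\,v_1v_2+\tilde\Gamma_{12}v_2^2+o(1)|v|^2 .
\end{equation}
Differentiating $\Psi$ and using \eqref{A1}, we obtain
\begin{align}
\p_x\Psi&=v_1+O(|v|^2+V_r+\ep^2),\label{Psix}\\
\p_t\Psi+\Lambda_1(U)\p_x\Psi&=\bar B-B+O\Big(\frac\ep r|\psi|+\ep V_r+\int_{x-r}^{x+r}\mu\Big).\label{Psit}
\end{align}
Since $\tilde\Gamma_{12}<0$, we have $B\le Cv_1^2-c|v|^2$. By \eqref{Psix},
\begin{equation}\label{Bup}
B\le C(\p_x\Psi)^2+o(1)V_r+C\ep^4 .
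\end{equation}

\emph{Step 2. Sup-convolution.} For a large fixed $J$ let
\[
M(t,x)=\max_{|x'-x|\le r}\Big[\Psi(t,x')-\frac{J^2\ep}r(x-x')^2\Big].
\]
At a maximizer $x'$ we have $J^2\ep(x-x')^2/r\le2N$, so $|x-x'|\lesssim r/J$. The function $M$ is Lipschitz and $|M|\le N$. Almost everywhere, $\nabla M(t,x)=\nabla\Psi(t,x')$ and
\[
(\p_xM)^2+\frac\ep r|x-x'|\,|\p_xM|\le C_J\frac\ep rN .
\]
Evaluate \eqref{Psit} and \eqref{Bup} at $x'$, and use $|\p_x\bar B|\lesssim V_r/r$. At almost every point of $2Q$,
\[
\bar B\le\p_tM+\Lambda_1(U)\p_xM+C_J\frac\ep rN+\Big(\frac CJ+o(1)\Big)V_{2r}+C\ep^4+C\int_{x-2r}^{x+2r}\mu .
\]
Apply $\langle\cdot\rangle$, and integrate the first two terms by parts. By \eqref{gradU} and \eqref{Nsmall}, the first three terms contribute $o(\ep^2)$. By \eqref{A7} the last one contributes $O(\ep^3)$. As $J$ is arbitrary, $\langle\bar B\rangle\le o(\ep^2)$.

Next, $\p_UB=O(|u-U|)$. Fubini's theorem, \eqref{gradU} and the bound $r|\nabla\chi|\lesssim\ep$ give $\langle\bar B\rangle=\langle B\rangle+o(\ep^2)$. So $\langle B\rangle\le o(\ep^2)$.

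\emph{Step 3. The cross term.} We have $\p_t\psi=-Df(U)v-f(u|U)+R_r$. Hence
\[
\det(\p_x\psi,\p_t\psi)=c_*v_1v_2+o(1)(|v|^2+V_r),
\]
where $c_*=(\Lambda_1-\Lambda_2)\det(\rev_1,\rev_2)$ at $\bar u$. The determinant is a divergence, so its weighted average is bounded by $C|Q|^{-1}\iint|\nabla\chi||\psi||\nabla\psi|\lesssim\ep^3$. Thus $\langle v_1v_2\rangle=o(\ep^2)$.

By \eqref{Bexp}, and by the same argument for the second family,
\[
\sum_j\tilde\Gamma_{ij}\langle v_j^2\rangle\le o(\ep^2),\qquad i=1,2 .
\]
By \eqref{Mmatrix}, $\langle v_j^2\rangle=o(\ep^2)$ for $j=1,2$.
\end{proof}

\subsection{Regularity in cases (b) and (c)}

\begin{proposition}\label{propimp}
There is $K\ge4$ with the following property. If $\ep\le1/K$, $\bar r/\ep\le1/K$ and $\mathcal P(\ep,\bar r,I)$ holds, then $\mathcal P(\ep/2,\bar r/K,I')$ holds, where $I'$ is $I$ shortened by $\bar r/\ep$ at each end.
\end{proposition}
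\begin{proof}
Otherwise there is a sequence of counterexamples with $K\to\infty$. Call a sequence of pairs $(y,r)$ \emph{admissible} if $r/\bar r\to0$, $t\in I$ and $\frac\ep r\dist(t,\p I)\to\infty$. Let $Q(y,r)$ be the square with center $y$ and side $r/\ep$. We show that every admissible sequence satisfies
\begin{equation}\label{goal}
\fint_{Q(y,r)}V_r=o(\ep^2),\qquad|\psi_r(y)|=o(\ep r).
\end{equation}
This is a contradiction, since a square of side $2r/\ep$ consists of four squares of side $r/\ep$. Write $Q=Q(y,r)$.

\emph{Step 1. For each fixed $D\ge1$, $\fint_{DQ}V_{\ep r}=o(\ep^2)$.} By \eqref{A2},
\[
\sum_{j\ge0}\fint_{8DQ}\frac{|\psi_{r_j}|^2}{r_j^2}\lesssim\ep^2,\qquad r_j=2^{-j}r .
\]
The number of scales $r_j$ in $[\ep r,r]$ tends to infinity. So one of them has $\fint_{8DQ}|\psi_{r_j}|=o(\ep r_j)$. Lemma \ref{lemH} gives $\fint_{2DQ}V_{r_j}=o(\ep^2)$, and \eqref{A2} gives the claim.

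\emph{Step 2. The first part of \eqref{goal}.} Fix $J$, and consider the tubes of Proposition \ref{proptube}(ii) for $y_0\in4Q$. We build them in a single chart of Riemann coordinates, so that $\sigma$ is Lipschitz in $\bar u$.

Suppose that the tubes from $(t_0,x_0)$ and $(t_0,x_0')$ meet. Their center curves satisfy
\[
|\dot X-\dot X'|\lesssim\frac\ep r|X-X'|+|\bar u-\bar u'| .
\]
Gronwall's lemma gives $|x_0-x_0'|\le C_J\big(r+\frac r\ep|\bar u-\bar u'|\big)$. For any fixed $D\ge2$, compare $\bar u$ and $\bar u'$ with $u^{Dr}$, using \eqref{ubar} and \eqref{A3}. This yields
\[
|\bar u-\bar u'|\lesssim\ep\log D+\frac{\ep|x_0-x_0'|}{Dr}.
\]
Choosing $D$ large in terms of $J$, we get $|x_0-x_0'|\le C_Jr$.

So each point lies in $\mathcal T(y_0)$ only for a set of $y_0$ of measure at most $C_Jr\tau$. By Fubini's theorem and Step 1,
\[
\fint_{4Q}\mathcal A\le\frac{C_J}{\ep^2}\fint_{C_JQ}V_{\ep r}=o(1).
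\]
Proposition \ref{proptube}(ii), for both families, gives $\fint_{4Q}|\psi_r|\lesssim\ep r(1/J+o(1))$. Since $J$ is arbitrary, Lemma \ref{lemH} applies and proves the first part of \eqref{goal}.

\emph{Step 3. The second part of \eqref{goal}.} Fix $J$, and cover $\mathcal T(y)$ by squares of side $r$ from a grid. They have the form $Q(y',\ep r)$, and any choice of them along the sequence is admissible. Apply Step 2 to the square on which the average of $V_{\ep r}$ is largest. We get $\mathcal A(y)=o(1)$. Hence $|\psi_r(y)|\lesssim\ep r(1/J+o(1))$ for every $J$.
\end{proof}

Fix $\ep_0\le1/K$. By uniform continuity, $\mathcal P(\ep_0,\bar r_0,(0,T))$ holds for all small $\bar r_0$. Iterating Proposition \ref{propimp} gives $|\psi_r|\le2^{-k}\ep_0r$ for $r\le K^{-k}\bar r_0$, at all times at distance more than $2\bar r_0/\ep_0$ from $0$ and $T$. By \eqref{A4}, $u$ is H\"older continuous in $x$, locally uniformly in $(0,T)$. So (a) holds, and Section \ref{seca} gives \eqref{oleinik}.

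\subsection{Uniqueness}
Let $u,u'$ be locally Lipschitz solutions that are continuous on $[0,T]$, satisfy \eqref{oleinik}, and agree at $t=0$. It is enough to show that they agree on some $[0,t_1]$, because the argument can be restarted at the last time up to which they agree. Below, $o(1)$ refers to $t_1\to0$.

Let $\psi=\phi-\phi'$, with $\psi(0,\cdot)=0$. Then
\[
\p_t\psi+A\p_x\psi=0,\qquad A=\int_0^1Df(u'+s(u-u'))\,ds,
\]
and $m:=\sup_{0<t\le t_1}\|\psi(t)\|_\infty/t$ is finite. Since $|u-u'|=o(1)$, the matrix $A$ has eigenvalues $\lambda_i$ and left eigenvectors $l_i$ that are smooth functions of $(u,u')$, and $\lambda_i=\Lambda_i(u)+o(1)$.

The flow of $\dot x=\lambda_1$ is locally bi-Lipschitz for $t>0$. So along almost every trajectory $\dot u=(\lambda_1-Df(u))\p_xu$, and \eqref{oleinik} holds at almost every time. In the Riemann coordinates of Lemma \ref{lement} this gives
\[
|\dot w_1|\le o(1)/t,\qquad\dot w_2\le C .
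\]
The second bound and the continuity of $u$ imply $\int_0^t|\dot w_2|=o(1)$. The same estimates hold for $u'$. Therefore $\int_0^ts|\dot l_1|\,ds=o(1)\,t$.

Along the trajectory, $\frac d{dt}(l_1\cdot\psi)=\dot l_1\cdot\psi$. Hence $|l_1\cdot\psi|\le o(1)\,mt$, and by continuity this holds everywhere. For the second family the one-sided bound is $\dot w_1\ge-C$, and the conclusion is the same. Thus $m\le o(1)\,m$, and $m=0$ for small $t_1$. This proves Theorem \ref{thmB}. \qed

\section{Proofs of Theorems \ref{thmgas} and \ref{thment}}\label{secex}

\begin{proof}[Proof of Theorem \ref{thmgas}]
For the $p$-system, with unknowns $(v,w)$ and flux $(-w,p(v))$, the eigenvectors are $(1,\pm\sqrt{-p'})$, and $\bb_1=\bb_2=(0,p''/2)$. For the isentropic Euler system, with flux $(m,m^2/\rho+p(\rho))$, they are $(1,m/\rho\mp\sqrt{p'})$, and
\[
\bb_1=\bb_2=\Big(0,\frac{(\rho p)''}{2\rho}\Big).
\]
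In both cases this vector is nonzero and is not an eigenvector, so $\Gamma_{i1}=\Gamma_{i2}\ne0$. Thus (C1) holds with $c=(1,1)$. The first equation is linear, which gives (C2).

For an ideal gas, with unknowns $(\rho,m,\mathsf E)$,
\[
f=\Big(m,\ \frac{3-\gamma}2\frac{m^2}\rho+(\gamma-1)\mathsf E,\ \gamma\frac{m\mathsf E}\rho-\frac{\gamma-1}2\frac{m^3}{\rho^2}\Big).
\]
Galilean transformations and scalings act linearly and simply transitively on the states. If the eigenvectors are transported by this action, $\Gamma$ changes only by a positive factor. So it suffices to consider the state with $\rho=1$, $m=0$ and sound speed $1$. There
\begin{gather*}
\rev_{1,3}=\Big(1,\mp1,\frac1{\gamma-1}\Big),\qquad\lev_{1,3}=\tfrac12(0,\mp1,\gamma-1),\qquad\bb_{1,3}=\Big(0,\frac{3-\gamma}2,\mp1\Big),\\
\rev_2=(1,0,0),\qquad\lev_2=(1,0,1-\gamma),\qquad\bb_2=0 .
\end{gather*}
Therefore
\[
\Gamma=\frac14\begin{pmatrix}-(\gamma+1)&0&-(5-3\gamma)\\4(\gamma-1)&0&-4(\gamma-1)\\5-3\gamma&0&\gamma+1\end{pmatrix}.
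\]
For $1<\gamma<5/3$ this matrix has rank $2$, and (C1) holds with $c=(1,1,2)$. The mass equation is linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thment}]
Here the two characteristic directions are fixed, so Gromov's one-directional convex integration \cite{Gr} can be used. Let
\[
A_+(w)=(w,w^2,w^2+w^3),\qquad A_-(z)=(z^2,z,z^2+z^3).
\]
Then $(u,E)=A_+(w)+A_-(z)$ and $(f,G)=-A_+(w)+A_-(z)$. Put $D_\pm=\frac12(\p_x\pm\p_t)$. Any $C^1$ map $\Phi$ into $\R^3$, with gradient periodic in $x$, $D_+\Phi=A_+(w)$ and $D_-\Phi=A_-(z)$, gives a continuous solution that conserves $E$.

Write $A_\pm(w)=M_\pm(w,w^2,w^3)$ with invertible matrices $M_\pm$. For a general $\Phi$, define $\kappa^\pm\in\R^3$ by
\[
D_\pm\Phi=M_\pm\mathbf m(\kappa^\pm),\qquad\mathbf m(\kappa)=(\kappa_1,\ \kappa_1^2+\kappa_2,\ \kappa_1^3+3\kappa_1\kappa_2+\kappa_3).
\]
The map $\mathbf m$ expresses moments in terms of cumulants and is a diffeomorphism. We must reach $\kappa_2^\pm=\kappa_3^\pm=0$. Where $\kappa_2>0$, let $s=\kappa_3/\kappa_2^{3/2}$.

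\emph{Step 1. One oscillation.} The first three moments of
\[
\frac{\cos2\pi\xi+b\cos4\pi\xi}{\sqrt{1+b^2}}
\]
are $0$, $\frac12$ and $\frac34b(1+b^2)^{-3/2}$. So, for some $s_0>0$, there is a smooth family of periodic functions $g(\xi;s)$, $|s|\le s_0$, with moments $0,\frac12,s$. Given a smooth cutoff $\chi(t)\in[0,1]$, set
\[
\kappa'(y,\xi)=\big(\kappa_1+\chi\sqrt{\kappa_2}\,g(\xi;s),\ (1-\chi^2/2)\kappa_2,\ (1-\chi^3)\kappa_3\big).
\]
Direct computation shows that the mean of $\mathbf m(\kappa')$ in $\xi$ is $\mathbf m(\kappa)$. Hence
\[
\Psi_\pm(y,\xi)=\int_0^\xi M_\pm\big[\mathbf m((\kappa^\pm)')-\mathbf m(\kappa^\pm)\big]
\]
is periodic in $\xi$. Replace $\Phi$ by
\[
\Phi+\frac1N\sum_\pm\Psi_\pm\big(y,N(x\pm t)\big).
\]
This turns $\kappa^\pm$ into $(\kappa^\pm)'+O(1/N)$, and changes nothing outside the support of $\chi$. Up to these errors, $|s|$ is at most tripled, and where $\chi=1$ it becomes $0$ while $\kappa_2$ is halved.

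In each use below, $\nabla\Phi$ has bounded derivatives and $\kappa_2$ has a positive lower bound on the support of $\chi$. We choose the successive $N$ so large that the errors in $\kappa_1$, $s$ and $\log\kappa_2$ have a sum as small as we wish.

\emph{Step 2. The initial value.} Start from the linear map with $\kappa^\pm=(0,\delta,0)$. For $k=0,1,\dots$, apply Step 1 with a cutoff $\chi_k$ equal to $1$ for $t\le2^{-k-1}$ and to $0$ for $t\ge2^{-k}$. On the support of $\chi_k$ we have $\kappa_2\lesssim2^{-k}\delta$, so the sequence converges in $C^1$. The limit $\Phi^*$ is smooth for $t>0$, where
\[
0<\kappa_2\lesssim\delta\min(t,1),\qquad|s|\le s_0/4,\qquad|\kappa_1|\lesssim\sqrt\delta .
\]

\emph{Step 3. The solutions.} Start from $\Phi^*$, and apply Step 1 with the cutoffs $1-\chi_k$. At each point at most one of them takes a value in $(0,1)$, and all later ones equal $1$. So $|s|\le s_0$ throughout, and $\kappa_2\lesssim2^{-k}\delta$ on the support of the $k$-th cutoff when it is used. The sequence converges in $C^1$ to a map $\Phi$ with $\kappa_2=\kappa_3=0$ and $|\kappa_1|\lesssim\sqrt\delta$.

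The corresponding solution has size $O(\sqrt\delta)$. Its initial value depends only on $\Phi^*$, because $\Phi=\Phi^*$ at $t=0$. For the same reason the solution determines $\Phi$. Finally, $\|\Phi-\Phi^*\|_\infty$ is positive, and it can be made arbitrarily small by increasing the frequencies. So there are infinitely many such solutions.
\end{proof}

\appendix
\section{Estimates on mollification}\label{app}
We use the notation of Section \ref{sectube}.

\begin{lemma}\label{lemA1}
For small $r$ and $j=0,1,2$,
\begin{equation}\label{A1}
r^2|\p_xu^r|^2+r^j|\p_x^jR_r|\lesssim V_r,\qquad|\p_tu^r|\lesssim|\p_xu^r|+V_r/r .
\end{equation}
If $H$ is an interval of length at least $r$, $H^*$ is its $10r$-neighborhood, $\rho\le2r$ and $r_j=2^{-j}r$, then
\begin{equation}\label{A2}
\int_H\Big(V_\rho+|u-u^\rho|^2+\sum_{j\ge0}\frac{|\psi_{r_j}|^2}{r_j^2}\Big)\lesssim\int_{H^*}V_r .
\end{equation}
For $r/2\le\rho\le r$ there are kernels $k^1,k^2$, in a fixed bounded subset of the Schwartz class, such that
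\begin{equation}\label{A3}
r\p_xu^r=r^{-2}k^1(\cdot/r)*\psi_r,\qquad u^r-u^\rho=r^{-2}k^2(\cdot/r)*\psi_r .
\end{equation}
Consequently, at each time,
\begin{equation}\label{A4}
\sup_{|x-x'|\le r}|u(x)-u(x')|\lesssim\sum_{j\ge0}\frac{\|\psi_{r_j}\|_\infty}{r_j}.
\end{equation}
\end{lemma}
\begin{proof}
For any constant state $c$ we have $\p_xu^r=\p_x(u-c)^r$ and $R_r=f(u|c)^r-f(u^r|c)$. Differentiate, and take for $c$ the mean of $u$ on $[x-r,x+r]$. Together with $\p_tu^r=-\p_x[f(u^r)+R_r]$, this gives \eqref{A1}.

For \eqref{A2} it suffices to treat $H=[x-r,x+r]$. The integrand does not change if $u$ is replaced by $(u-c)1_{[x-3r,x+3r]}$. Use Young's inequality for the first two terms. For the sum, use Plancherel's theorem and
\[
\sum_j\frac{|1-\hat\varphi(2^{-j}\xi)|^2}{|2^{-j}\xi|^2}\lesssim1.
\]
The integral is thus $O(rV_{3r}(x))$. Comparing means along a chain of overlapping intervals gives $rV_{3r}(x)\lesssim\int_{x-3r}^{x+3r}V_r$.

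The function $1-\hat\varphi$ has a zero of order exactly two at the origin, is positive elsewhere, and tends to $1$ at infinity. Hence
\[
\frac{\xi^2\hat\varphi(\xi)}{1-\hat\varphi(\xi)}\qquad\text{and}\qquad\frac{\xi\,\big(\hat\varphi(\xi)-\hat\varphi(\rho\xi/r)\big)}{1-\hat\varphi(\xi)}
\]
are Schwartz functions. This proves \eqref{A3}. For \eqref{A4}, write $u=u^r+\sum_{j\ge0}(u^{r_{j+1}}-u^{r_j})$.
\end{proof}

\begin{lemma}\label{lemA2}
Let $U=u^\rho$ and $v=u-U$. For an entropy pair $(S,q_S)$,
\begin{multline}\label{A5}
\p_t\big[S(u)-S(u|U)\big]+\p_x\big[q_S(u)-q_S(u;U)\big]\\
=\pi_S:=D^2S(U)\big(\p_xU,f(u|U)\big)-D^2S(U)(\p_xR_\rho,v),
\end{multline}
and $|\pi_S|\lesssim\omega(\rho)^3/\rho$, where $\omega$ is the modulus of continuity of $u$ in $x$.

Suppose that $|\psi_\rho|\le\ep\rho$ at the times considered, with $\ep$ small. If $H'\subset H$ are intervals, $|H|\ge\rho$, and $H^*$ is the $10\rho$-neighborhood of $H$, then
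\begin{equation}\label{A6}
\Big|\int_{H'}\pi_S\Big|\lesssim\frac\ep\rho\int_{H^*}V_\rho .
\end{equation}
In case {\rm(b)}, for every square $Q$ of side at least $\rho/\ep$, with time slices $Q_t$,
\begin{equation}\label{A7}
\mu(Q)+\sup_t\int_{Q_t}|v|^2\,dx\lesssim\frac\ep\rho\iint_{2Q}V_\rho .
\end{equation}
\end{lemma}
\begin{proof}
The two brackets in \eqref{A5} are $S(U)+\nabla S(U)v$ and $q_S(U)+\nabla S(U)(f(u)-f(U))$. They are affine in $u$ and $f(u)$, with $C^1$ coefficients, so they may be differentiated in distributions. The identity follows from \eqref{cons}, from $\p_tU=-Df(U)\p_xU-\p_xR_\rho$, and from the symmetry of $D^2S\,Df$. The pointwise bound follows from \eqref{A1}.

By \eqref{A3}, $|\p_xU|\lesssim\ep/\rho$. So the first term of $\pi_S$ satisfies \eqref{A6}, by \eqref{A2}. In the second term write $v=\p_x\psi_\rho$ and integrate by parts. The boundary terms are controlled by
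\[
\sup_H|\p_xR_\rho|\le\frac1{|H|}\int_H|\p_xR_\rho|+\int_H|\p_x^2R_\rho| ,
\]
and \eqref{A1} completes the proof of \eqref{A6}.

In case (b), $\p_tE(u|U)+\p_xG(u;U)+\mu=-\pi_E$, with $E(u|U)$ comparable to $|v|^2$ and $|G(u;U)|\lesssim|v|^2$. Take a cutoff equal to $1$ near $Q$, supported in $\frac32Q$, with gradient bounded by $C$ over the side of $Q$. Test the identity with it, up to an arbitrary time. The term $\pi_E$ is bounded by \eqref{A6}, after an integration by parts in $x$. The terms with derivatives of the cutoff are bounded by \eqref{A2}. This gives \eqref{A7}.
\end{proof}

\end{document}
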